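# Kashiwara's conjecture in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the decomposition theorem, the relative hard Lefschetz theorem and the semisimplicity of graded nearby cycles for every semisimple ℓ-adic perverse sheaf over an algebraically closed field of characteristic p. No purity, arithmeticity or tameness is assumed. The main step is a proof of the strong density conjecture of Esnault and Kerz. We also prove de Jong's conjecture on arithmetic fundamental groups for every ℓ ≠ p, including ℓ = 2.

## 1. Introduction

Kashiwara [Ka] conjectured that proper direct images and graded nearby cycles preserve semisimplicity of holonomic D-modules. Mochizuki [Mo], following Sabbah [Sa], proved this using harmonic metrics. Our starting point is Källström's paper [Kä], which seeks algebraic proofs. It gives one for direct images under finite maps, and for certain inverse images.

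We treat ℓ-adic sheaves in characteristic $p$, where wild ramification takes the place of irregular singularities. Here no analytic method is available, and the statement itself has been open.

Throughout, $\ell\ne p$ are primes and a variety is a separated scheme of finite type over a field. Sheaves have coefficients in $\overline{\mathbb Q}_\ell$ unless stated otherwise.

**Theorem A.** *Let $X$ be a variety over an algebraically closed field $k$ of characteristic $p$, and let $P$ be a semisimple perverse sheaf on $X$.*

1. *If $f:X\to Y$ is proper, then $Rf_*P\simeq\bigoplus_i{}^pH^i(Rf_*P)[-i]$, and each ${}^pH^i(Rf_*P)$ is semisimple.*
2. *If $f$ is projective and $\eta$ is the class of a relatively ample line bundle, then $\eta^i:{}^pH^{-i}(Rf_*P)\to{}^pH^{i}(Rf_*P)(i)$ is an isomorphism for all $i\geq0$.*
3. *For every $g:X\to\mathbb A^1$, the perverse sheaf $\operatorname{gr}^W\Psi_gP$ is semisimple.*

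In (3), $\Psi_gP$ is the perverse sheaf of nearby cycles at $0$. An open subgroup of inertia acts on it through a quotient $\mathbb Z_\ell$, and $W$ is the monodromy filtration of the unipotent part of a generator.

**Corollary.** *The inverse image of a semisimple local system under any morphism of connected normal $k$-varieties is semisimple.*

Now let $X_0$ be smooth and geometrically connected over $\mathbb F_q$. Put $X=X_0\otimes\overline{\mathbb F}_q$ and $G=\pi_1(X)$. Fix a continuous semisimple representation $\bar\rho:G\to GL_r(\mathbb F)$, where $\mathbb F$ is finite of characteristic $\ell$.

Let $S_{\bar\rho}$ be the set of isomorphism classes of semisimple local systems with semisimplified reduction $\bar\rho$. It has a Noetherian Zariski topology, recalled in §3. After enlarging $q$, Frobenius acts on it by a homeomorphism $\Phi$. The periodic points of $\Phi$ are called *arithmetic*.

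**Theorem B** (the Strong Conjecture of [EK2]). *If a closed subset $Z\subset S_{\bar\rho}$ satisfies $\Phi^n(Z)=Z$ for some $n\geq1$, then its arithmetic points are Zariski dense in it.*

**Theorem C** (de Jong's conjecture). *Let $X_0$ be a normal geometrically connected variety over $\mathbb F_q$, and let $K$ be a local field of characteristic $\ell$. For every continuous $\rho:\pi_1(X_0)\to GL_n(K)$, the group $\rho(\pi_1(X))$ is finite.*

### Previous results

*Theorem A* was known for pure sheaves by [BBD] and Gabber's theorem [BB]. By Lafforgue [Laf] it therefore holds for arithmetic sheaves over $\overline{\mathbb F}_p$. For arithmetic sheaves over other fields see [SZ] and the recent paper [Zu]. Esnault and Kerz [EK1] proved hard Lefschetz for arbitrary rank one twists of arithmetic sheaves. Drinfeld deduced the characteristic zero statement from de Jong's conjecture and explicitly left characteristic $p$ open [Dr, §§1.7–1.8].

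*Theorem B* was proved in [EK1, EK2] in three cases:

- in rank one, when $X$ is proper or a torus;
- in tame rank two on $\mathbb P^1\setminus\{0,1,\infty\}$;
- for $Z=S_{\bar\rho}$, when $X$ is a curve, $\bar\rho$ is absolutely irreducible and $\ell>2$.

*Theorem C* was proved by de Jong for $n\le2$ [dJ], and by Böckle and Khare under additional hypotheses [BK]. Gaitsgory [Ga2] treated $\ell\neq2$, with the range $\ell\le 2n$ in outline. The case $\ell=2$, $n\geq3$ is new. Our proof is uniform in $\ell$ and uses geometric Langlands only with $\overline{\mathbb Q}_\ell$-coefficients.

### Method

We follow Drinfeld's strategy. The local systems violating Theorem A form a Frobenius-stable set with no arithmetic point, and one shows that this set is empty. Drinfeld finds arithmetic points because Frobenius fixed schemes on a *smooth* space are complete intersections, hence flat over $\mathbb Z_\ell$ once they are finite. Over $\mathbb C$ he can arrange smoothness by varying $\ell$. In characteristic $p$ one cannot, and fixed schemes on singular spaces can have torsion.

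Our main observation (§2) is that a single nonzero function kills the torsion of all these fixed schemes at once. This gives Theorem B in §3. Sections 4 and 5 deduce Theorem A; for hard Lefschetz such a deduction was outlined in [EK2, §9]. Section 6 proves Theorem C and does not use Theorems A or B.

## 2. Torsion in fixed-point schemes

Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_\ell$, with uniformizer $\varpi$ and residue field $\mathbb F$. Let $(R,\mathfrak m)$ be a complete Noetherian local $\mathcal O$-algebra with residue field $\mathbb F$.

A *point* of $R$ is an $\mathcal O$-homomorphism $R\to\overline{\mathbb Q}_\ell$ whose image is finite over $\mathcal O$. The ring $R[1/\ell]$ is Jacobson, and its maximal ideals come from points. For an $\mathcal O$-automorphism $\phi$ of $R$, put
$$I_\phi=(\phi(r)-r: r\in R).$$

In this section $R$ is a domain containing $\mathcal O$, of dimension $d+1$. It is finite over a subring $A=\mathcal O[[x_1,\dots,x_d]]$. The first lemma is due to Roberts and Schenzel; see [BH, §8.1].

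**Lemma 2.1.** *There is a nonzero $c_0\in R$ such that, for every system of parameters $y_1,\dots,y_{d+1}$,*
$$c_0\cdot\big((y_1,\dots,y_d):y_{d+1}\big)\subset(y_1,\dots,y_d).$$

*Proof.* The $A$-modules $\operatorname{Ext}^j_A(R,A)$ are torsion for $j>0$. By local duality, some nonzero $b\in A$ kills $H^i_{\mathfrak m}(R)$ for all $i\le d$.

The Koszul complex $C$ on the $y_j$ has homology of finite length, so $C\simeq R\Gamma_{\mathfrak m}C$. Hence $H_1(C)$ has a filtration whose graded pieces are subquotients of $H^i_{\mathfrak m}(C_{i+1})$, for $0\le i\le d$. Thus $c_0=b^{d+1}$ kills $H_1(C)$. This module surjects onto $((y_1,\dots,y_d):y_{d+1})/(y_1,\dots,y_d)$. ∎

**Proposition 2.2.** *Let $\phi_1,\phi_2,\dots$ be $\mathcal O$-automorphisms of $R$ such that each $R/I_{\phi_n}$ is finite over $\mathcal O$. There is a nonzero $c\in R$ that kills the $\mathcal O$-torsion of $R/I_{\phi_n}$ for every $n$.*

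*Proof.* Put $B=R\widehat\otimes_{\mathcal O}R$. Define surjections $\mu,\mu_n:B\to R$ by
$$\mu(r\otimes r')=rr',\qquad \mu_n(r\otimes r')=r\phi_n(r'),$$
and let $I=\ker\mu$. Then $\mu_n(I)=I_{\phi_n}$, and $\mu_n\equiv\mu$ modulo $I_{\phi_n}$.

The module $I/I^2$ is the module of continuous differentials of $R$ over $\mathcal O$. Since $\operatorname{Frac}R$ is separable over $\operatorname{Frac}A$, the space $V=(I/I^2)\otimes_R\operatorname{Frac}R$ has dimension at most $d$.

We choose $g_1,\dots,g_d\in I$ such that:

(a) $\dim R/(\varpi,\mu_ng_1,\dots,\mu_ng_i)=d-i$ for all $n$ and all $i\le d$;

(b) $g_1,\dots,g_d$ span $V$.

Suppose $g_1,\dots,g_{i-1}$ have been chosen. For each $n$, consider the finitely many primes $\mathfrak q\supset(\varpi,\mu_ng_1,\dots,\mu_ng_{i-1})$ with $\dim R/\mathfrak q=d-i+1$. None contains $I_{\phi_n}$, because $R/(\varpi,I_{\phi_n})$ is finite. So $\mu_n(I)$ has nonzero image in the infinite domain $R/\mathfrak q$, and $I\cap\mu_n^{-1}(\mathfrak q)$ has infinite index in $I$. If $g_1,\dots,g_{i-1}$ do not span $V$, the preimage in $I$ of their span is another ideal of infinite index.

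These countably many ideals are closed subgroups of Haar measure zero in the compact group $I$. Choose $g_i$ outside their union. This achieves (a) and (b).

By (b) and Nakayama's lemma over $B_I$, there is $h\in B\setminus I$ with $hI\subset(g_1,\dots,g_d)$. Put $c=c_0\mu(h)$, which is nonzero.

Suppose $\varpi^mu\in I_{\phi_n}$ with $m\geq1$. Then
$$\varpi^m\mu_n(h)u\in(\mu_ng_1,\dots,\mu_ng_d).$$
By (a), the elements $\mu_ng_1,\dots,\mu_ng_d,\varpi^m$ form a system of parameters. Lemma 2.1 gives $c_0\mu_n(h)u\in I_{\phi_n}$. Since $\mu_n(h)\equiv\mu(h)$ modulo $I_{\phi_n}$, we get $cu\in I_{\phi_n}$. ∎

**Theorem 2.3.** *Let $\phi$ be an $\mathcal O$-automorphism of $R$. Suppose that for all $n\geq1$ the ring $R/I_{\phi^n}$ is finite over $\mathcal O$ and becomes reduced after inverting $\ell$. Then no nonzero element of $R$ vanishes at all periodic points of $\phi$.*

*Proof.* Suppose $u$ vanishes at all periodic points. By reducedness its image in each $R/I_{\phi^n}$ is $\mathcal O$-torsion. Proposition 2.2 gives $c\ne0$ with $cu\in\bigcap_nI_{\phi^n}$.

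Each ring $R/\mathfrak m^j$ is finite, so some power $\phi^n$ acts trivially on it. Then $I_{\phi^n}\subset\mathfrak m^j$. Hence $cu\in\bigcap_j\mathfrak m^j=0$, and $u=0$. ∎

## 3. Proof of Theorem B

Enlarging $q$, take a rational base point $x$ and let $\Phi$ act on $G$ by conjugation by the geometric Frobenius at $x$. We use the following known results.

**Pseudodeformations** ([Che], [EK2, §4], [WE, Prop. 3.6]). The determinant of $\bar\rho$, in Chenevier's sense, has a universal deformation ring $R^{\rm ps}$ over $\mathcal O$. This ring is complete, Noetherian and local. It is topologically generated by the coefficients of the characteristic polynomials of elements of $G$, and its formation commutes with enlarging $\mathcal O$.

Its points $z$ correspond bijectively to the elements $\rho_z$ of $S_{\bar\rho}$. The Zariski topology is that of the maximal spectrum of $R^{\rm ps}\otimes_{\mathcal O}\overline{\mathbb Q}_\ell$.

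The universal determinant factors through a module-finite $R^{\rm ps}$-algebra $\mathcal C$, which is spanned by the image of a continuous homomorphism $G\to\mathcal C^\times$. Over an algebraically closed field, a determinant on an algebra comes from a unique semisimple representation of that algebra.

**Purity** ([Laf, VII.7], [D2, §1.3 and 3.3.5]). An irreducible local system on $X$ whose class is fixed by $\Phi$ extends to a lisse sheaf on $X_0$ that is pure of weight $0$. If $V$ is a lisse Weil sheaf that is pure of weight $0$, then $H^1(X,V)$ has weights at least $1$.

**Lemma 3.1.** *The ring $R^{\rm ps}/I_{\Phi^n}$ is finite over $\mathcal O$.*

*Proof.* Otherwise $R^{\rm ps}/(\varpi,I_{\Phi^n})$ has a quotient that is a one-dimensional domain. Normalizing it gives a continuous $\Phi^n$-invariant map $\theta:R^{\rm ps}\to K$ with infinite image, where $K$ is a local field of characteristic $\ell$.

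The associated semisimple representation factors through $\mathcal C\otimes_\theta\overline K$. After a finite extension of $K$, it is therefore a sum of continuous absolutely irreducible representations over $K$. Their classes are permuted by $\Phi^n$.

Let $\sigma$ be one of them. Then $\sigma\circ\Phi^m=u\sigma u^{-1}$ for some $m\geq 1$ and some matrix $u$. Enlarging $K$, we may assume $\det u=1$. Since $u$ normalizes the order $\mathcal O_K[\sigma(G)]$ of the matrix algebra, it generates a relatively compact group. So $\sigma$ extends continuously to $\pi_1(X_0\otimes\mathbb F_{q^m})$.

By Theorem C, $\sigma(G)$ is finite. Thus all characteristic polynomials have coefficients in the finite constant field of $K$. This forces $\theta$ to have finite image, a contradiction. ∎

The next lemma uses weights in the manner of Litt [Li].

**Lemma 3.2.** *The ring $(R^{\rm ps}/I_{\Phi^n})[1/\ell]$ is reduced.*

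*Proof.* We may assume $n=1$. By Lemma 3.1 it suffices to show that every $\mathcal O$-homomorphism $v:R^{\rm ps}/I_\Phi\to\overline{\mathbb Q}_\ell[\varepsilon]$, where $\varepsilon^2=0$, has image in $\overline{\mathbb Q}_\ell$.

Let $t=t_0+\varepsilon\lambda:\overline{\mathbb Q}_\ell[G]\to\overline{\mathbb Q}_\ell[\varepsilon]$ be the corresponding trace. It is $\Phi$-invariant. By Newton's identities it suffices to prove $\lambda=0$. Put
$$\Lambda=\overline{\mathbb Q}_\ell[G]/\{a: t(ab)=0\text{ for all }b\}.$$
This is a subquotient of $\mathcal C\otimes_v\overline{\mathbb Q}_\ell[\varepsilon]$. So it is finite-dimensional, and $G$ acts continuously on it by left multiplication. Also $\Phi$ acts on it as an algebra automorphism. Let $J$ be its radical, and write $\bar\Lambda=\Lambda/J=\prod_i\operatorname{End}(V_i)$.

We claim that the eigenvalues of $\Phi$ on $J$ have negative weights. To prove this we may replace $\Phi$ by a power. Then each $V_i$ extends to a pure sheaf of weight $0$, and $\Phi$ acts on $\operatorname{End}(V_i)$ by conjugation by the Frobenius at $x$. The Weil sheaf defined by $\bar\Lambda$ is thus $\bigoplus_iV_i\otimes(V_{i,x})^\vee$, which is pure of weight $0$.

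Every $G$-map $\Lambda/J^2\to\bar\Lambda$ kills $J/J^2$. The connecting homomorphism is therefore a $\Phi$-equivariant injection
$$H:=\operatorname{Hom}_G(J/J^2,\bar\Lambda)\hookrightarrow\operatorname{Ext}^1_G(\bar\Lambda,\bar\Lambda)=H^1(X,\mathcal End\,\bar\Lambda).$$
So $H$ has weights at least $1$. Since $J/J^2$ is a module over the semisimple algebra $\bar\Lambda$, evaluation embeds it in $\operatorname{Hom}(H,\bar\Lambda)$. Hence its weights are at most $-1$. Each $J^i/J^{i+1}$ is a quotient of $(J/J^2)^{\otimes i}$, which proves the claim.

It follows that $J=(\Phi-1)J$, so $\lambda(J)=0$. For an idempotent $e\in\Lambda$, the pseudocharacter identity evaluated at $(e,\dots,e)$ reads $\prod_{i=0}^r(t(e)-i)=0$. Thus $t(e)$ is an integer and $\lambda(e)=0$. The idempotents of $\bar\Lambda$ span it and lift to $\Lambda$, so $\lambda=0$. ∎

*Proof of Theorem B.* Replacing $\Phi$ by a power, we may assume that $Z$ is irreducible and $\Phi$-stable. Suppose a nonzero regular function on $Z$ vanishes at all its arithmetic points. After enlarging $\mathcal O$, the set $Z$ is the set of points of a $\Phi$-stable quotient domain $R\supset\mathcal O$ of $R^{\rm ps}$, and a nonzero multiple of the function lies in $R$.

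Each $R/I_{\Phi^n}$ is a quotient of $R^{\rm ps}/I_{\Phi^n}$. By Lemmas 3.1 and 3.2 it is finite over $\mathcal O$, and it is a product of fields after inverting $\ell$. This contradicts Theorem 2.3. ∎

## 4. Families of perverse sheaves

In this section varieties are over $\overline{\mathbb F}_p$.

### 4.1. Coefficients

Let $A$ be a complete regular local ring with finite residue field of characteristic $\ell$. We use Ekedahl's categories $D^b_c(Y,A)$ [Ek, Thms. 6.3 and 7.2].

They have the six operations and a standard t-structure. Cohomology sheaves are lisse along some stratification, and lisse sheaves are continuous representations of $\pi_1$ on finite $A$-modules. Stalks, $R\Gamma$ and $R\operatorname{Hom}$ are perfect complexes of $A$-modules. The perverse t-structure is obtained by gluing, as in [BBD, §§1.4, 2.2].

If $A\to A'$ is a finite homomorphism of such rings, then $A'$ is a perfect $A$-module, and $-\otimes^L_AA'$ commutes with the six operations. So each point $a$ of $A$ gives a specialization functor $C\mapsto C_a\in D^b_c(Y,\overline{\mathbb Q}_\ell)$ that commutes with them.

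### 4.2. General specialization

Let $A=\mathcal O[[x_1,\dots,x_d]]\subset R$ be as in §2. A statement holds for *general* $z$ if it holds at all points of $R$ outside the zero set of one nonzero element.

A *family* is a perverse $A$-sheaf $Q$ with an $A$-algebra homomorphism $R\to\operatorname{End}(Q)$. Families form an abelian category.

For general $z$, with $a=z|_A$, the algebra $R\otimes_{A,a}\overline{\mathbb Q}_\ell$ is a product of copies of $\overline{\mathbb Q}_\ell$, indexed by the points above $a$. Let $Q_z$ be the direct summand of $Q_a$ belonging to $z$.

**Lemma 4.1.** *For general $z$, the complex $Q_z$ is perverse. Any given construction made from finitely many direct and inverse images, tensor products with free lisse $\mathbb Z_\ell$-sheaves, perverse cohomology objects, kernels and cokernels commutes with $Q\mapsto Q_z$ for general $z$. Moreover, either $Q_z=0$ for general $z$, or $Q_z\ne0$ for general $z$.*

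*Proof.* Given $C\in D^b_c(Y,A)$, choose a stratification by smooth connected strata $i:S\to Y$ such that all $\mathcal H^ji^*C$ and $\mathcal H^ji^!C$ are lisse. These sheaves are given by finitely many finite $A$-modules, which become free after inverting one nonzero element. So their formation commutes with specialization at general $a$.

Therefore, if $C$ lies in ${}^pD^{\le0}$ or ${}^pD^{\ge0}$, so does $C_a$ for general $a$. Applying this to truncation triangles shows that the perverse cohomology of $C$ commutes with general specialization. Kernels and cokernels are perverse cohomology objects of cones. The other operations commute with every specialization. All these operations are $A$-linear functors, so they respect the summands indexed by $z$.

Finally, the stalks of the cohomology sheaves of $Q$ are finite $R$-modules. For general $z$, their fibres at $z$ are the stalks of the cohomology sheaves of $Q_z$. The last assertion follows, according to whether these modules are all torsion or not. ∎

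In particular, images and intermediate extensions commute with general specialization.

**Lemma 4.2.** *Every family has a finite filtration by subfamilies whose graded pieces are semisimple at general $z$.*

*Proof.* We use Noetherian induction on a closed subset $Y'$ containing the support of $Q$. Choose a nonempty smooth connected open $j:U\to Y'$ with $j^*Q=L[\dim U]$, where $L$ is lisse.

Filter $L$ by $R[\pi_1(U)]$-submodules $L_i$ whose graded pieces become simple or zero over $\operatorname{Frac}R$. The images of ${}^pH^0j_!(L_i[\dim U])\to Q$ extend this filtration to $Q$, with last quotient supported on $Y'\setminus U$. So we may assume that $L\otimes_R\operatorname{Frac}R$ is semisimple.

The family $j_{!*}j^*Q$ is canonically a subquotient of $Q$, and the remaining pieces are supported on $Y'\setminus U$. By induction and Lemma 4.1, it suffices to show that $L_z$ is semisimple for general $z$.

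The image $D$ of $R[\pi_1(U)]$ in $\operatorname{End}_R(L)$ is a finite $R$-algebra. It is semisimple over $\operatorname{Frac}R$, a field of characteristic zero, so its trace form is generically nondegenerate. Hence $D_z$ is semisimple for general $z$, and so is its module $L_z$. ∎

**Proposition 4.3.** *If $Q_z$ is semisimple for a Zariski dense set of $z$, then it is semisimple for general $z$.*

*Proof.* By Lemma 4.2 it suffices to prove the following. If an exact sequence of families $0\to Q'\to Q\to Q''\to0$ splits at a dense set of points, then it splits at general $z$.

Its class $e$ lies in $N=\operatorname{Hom}_{D^b_c(Y,A)}(Q'',Q'[1])$, which is a finite $R$-module through $Q'$. Since $R\operatorname{Hom}(Q'',Q')$ is perfect, for general $z$ we have
$$N\otimes_{R,z}\overline{\mathbb Q}_\ell=\operatorname{Ext}^1(Q''_a,Q'_z).$$
The sequence at $a$ is the direct sum of the sequences at the points above $a$. So $e$ vanishes at $z$ exactly when the sequence at $z$ splits.

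By generic freeness, an element of $N$ that vanishes at a dense set of points is torsion. It then vanishes at general $z$. ∎

## 5. Proof of Theorem A

### Step 1. Reduction to three properties

It suffices to prove the following for all semisimple $P$, all projective $f$ and all $g$:

(a) every ${}^pH^iRf_*P$ is semisimple;

(b) relative hard Lefschetz holds for $f$ and $P$;

(c) $\operatorname{gr}^W\Psi^u_gP$ is semisimple, where $\Psi^u_g$ denotes unipotent nearby cycles.

Indeed, (b) implies that $Rf_*P$ splits, by Deligne's criterion [D1]. This gives (1) for projective maps.

Let $f$ be proper and $P$ simple. Chow's lemma gives a projective birational map $h$ onto the support of $P$ such that $fh$ is projective. Let $P'$ be the simple perverse sheaf on the source of $h$ that agrees generically with $P$. Then $P$ is a summand of $Rh_*P'$. So $Rf_*P$ is a summand of $R(fh)_*P'$, and (1) follows.

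For (3), we may replace $\mathbb A^1$ by a curve over it that is étale away from a chosen point above $0$. This does not change nearby cycles, and étale pullback preserves semisimplicity. Taking a local coordinate on that curve, we may assume that the whole inertia group acts through $\mathbb Z_\ell(1)$.

Let $T$ be a topological generator of $\mathbb Z_\ell(1)$. Each generalized eigenspace of $T$ is the unipotent nearby cycle sheaf of a twist of $P|_{g\ne0}$ by a rank one local system on $\mathbb G_m$. So (c) implies (3).

We recall Beilinson's description of $\Psi^u_g$ [Be]. Let $j:\{g\ne0\}\to X$ be the inclusion, and let $\mathcal J_m$ be the lisse sheaf $\mathbb Z_\ell[T]/(T-1)^m$ on $\mathbb G_m$. Put
$$\Psi_m(P)=\ker\big(j_!(j^*P\otimes g^*\mathcal J_m)\to Rj_*(j^*P\otimes g^*\mathcal J_m)\big).$$
Then $\Psi_m(P)$ is the kernel of $(T-1)^m$ on $\Psi^u_gP$. Up to inversion, the monodromy is induced by the action of $T$ on $\mathcal J_m$. The maps $\mathcal J_m\hookrightarrow\mathcal J_{m+1}$ induce the natural inclusions. In particular, if $\Psi_m(P)=\Psi_{m+1}(P)$, then both equal $\Psi^u_gP$.

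### Step 2. Reduction to $\overline{\mathbb F}_p$

This reduction is standard and is stated in [Dr, §1.7]. It uses the specialization method of [BBD, §6.1], which holds in every characteristic; see [Dr, §4] and [SZ, §3.3].

The method starts from finitely many $k$-varieties, morphisms, line bundles and constructible complexes, and finitely many specified applications of the six operations. It produces a specialization of the geometric data to $\overline{\mathbb F}_p$. It also produces equivalences between full triangulated subcategories containing the given complexes and corresponding subcategories over $\overline{\mathbb F}_p$.

These equivalences are perverse t-exact and commute with the specified operations and Chern classes. The perverse hearts on both sides are closed under subquotients, so semisimplicity is preserved and reflected.

Fix $m$ with $\Psi_m(P)=\Psi_{m+1}(P)$. Then (a)–(c) involve only finitely many such operations. So we may assume $k=\overline{\mathbb F}_p$.

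### Step 3. The bad locus is empty

We may assume $P$ simple, so $P=IC(U,L)$ with $U\subset X$ smooth, connected and locally closed. Choose $\mathbb F_q$ over which $U$, $X$, $f$, $g$, the line bundle and the semisimplified reduction $\bar\rho$ of $L$ are defined. Form $S_{\bar\rho}$ for $U$, with $G=\pi_1(U)$.

Call $z\in S_{\bar\rho}$ *good* if (a)–(c) hold for $IC(U,\rho_z)$, and *bad* otherwise. By transport of structure, the bad set is $\Phi$-stable.

Arithmetic points are good. Indeed, by purity their irreducible constituents descend to pure sheaves over a finite field. Then (a) and (b) follow from [BBD, 5.1.14, 5.3.2, 5.3.8, 5.4.10]. Gabber's theorem [BB, 5.1.2] says that each $\operatorname{gr}^W_i\Psi^u_g$ is pure, so (c) follows from [BBD, 5.3.8].

Suppose that the bad set is nonempty, and let $Z$ be an irreducible component of its closure. The bad points are dense in $Z$. A power of $\Phi$ preserves $Z$, so by Theorem B the good points are dense in $Z$ too. We obtain a contradiction by showing that a general point of $Z$ is good.

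Enlarging $\mathcal O$, write $Z$ as the set of points of a quotient domain $R$ of $R^{\rm ps}$, and choose $A\subset R$ as in §2. Let $D$ be the quotient of $\mathcal C\otimes_{R^{\rm ps}}R$ by the kernel of the bilinear form $(a,b)\mapsto t(ab)$, where $t$ is the universal trace. It is a finite $R$-module with a continuous action of $G$ by left multiplication.

For general $z$ the form on $D_z$ is nondegenerate. Since $\rho_z$ is semisimple in characteristic zero, $D_z$ is then the image of $\overline{\mathbb Q}_\ell[G]$ under $\rho_z$. Thus $D_z$ is a semisimple $G$-module with the same simple constituents as $\rho_z$.

Consider the family $\mathcal P=IC(U,D)$. By Lemma 4.1, $\mathcal P_z=IC(U,D_z)$ for general $z$. Such a $z$ is good exactly when $\mathcal P_z$ satisfies (a)–(c).

Property (a) holds for general $z$ by Proposition 4.3, applied to the families ${}^pH^iRf_*\mathcal P$.

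The kernels and cokernels of the Lefschetz maps for $\mathcal P$ are families that vanish at a dense set of points. By Lemma 4.1 they vanish at general $z$. This gives (b).

For (c), we first find one $m$ such that $\Psi_{m+1}(\mathcal P)/\Psi_m(\mathcal P)$ vanishes at general $z$. If there is none, Lemma 4.1 gives for each $m$ a nonzero $r_m\in R$ such that $\Psi_m(\mathcal P_z)\ne\Psi_{m+1}(\mathcal P_z)$ whenever $z(r_m)\ne0$.

Each $r_m$ divides a nonzero element of $A$. By Baire's theorem, there is a point of $(\varpi\mathcal O)^d$ at which none of these countably many power series vanishes. For $z$ above it, the chain $\Psi_m(\mathcal P_z)$ never stabilizes. This is impossible, because $\Psi^u_g\mathcal P_z$ has finite length.

For the $m$ just found, the family $\Psi_m(\mathcal P)$ specializes to $\Psi^u_g\mathcal P_z$ at general $z$. Its monodromy filtration is built from kernels and images of powers of $T-1$, so it also commutes with general specialization. Proposition 4.3, applied to $\operatorname{gr}^W\Psi_m(\mathcal P)$, gives (c).

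So a general point of $Z$ is good, which is the desired contradiction. Hence $L$ is good. ∎

*Proof of the Corollary.* A dominant morphism of connected normal varieties has open image on fundamental groups. So semisimplicity of a local system can be tested after a dominant pullback. By de Jong's alterations we may therefore assume that source and target are smooth.

Factor the morphism through its graph and shrink. By induction on the codimension, we reduce to the inclusion of the fibre $g^{-1}(0)$ of a smooth function $g$. The nearby cycles of a local system are then its restriction to that fibre, with trivial monodromy. Apply Theorem A(3). ∎

## 6. Proof of Theorem C

We lift $\rho$ to a family in which Frobenius acts semilinearly. In this family geometric Langlands holds up to $\ell$-power torsion, and we show that such torsion contributes nothing to traces.

### 6.1. Reduction to an identity

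By [dJ, §2, Thm. 2.17], we may assume that $X_0$ is a smooth projective curve and that $\rho|_G$ is absolutely irreducible. Class field theory settles $n=1$, and hence genus at most $1$. So let $n\geq2$ and let the genus $g_X$ be at least $2$.

Enlarging $K=\mathbb F((t))$, twisting and conjugating, we may assume that $\mathbb F$ contains the $p$-th roots of unity, that $\det\rho$ has finite order, and that $\rho$ takes values in $GL_n(\mathbb F[[t]])$. Put $\mathcal O=W(\mathbb F)$ and fix a nontrivial character $\psi:\mathbb F_q\to\mathcal O^\times$. For a closed point $x$, put $\gamma_x=\rho(\mathrm{Fr}_x)$ and $q_x=q^{\deg x}$.

As in [dJ, §4], it suffices to construct a nonzero unramified $K$-valued cusp form whose Hecke eigenvalues are the $\operatorname{tr}\wedge^i\gamma_x$, up to powers of $q_x$. Indeed, cusp forms with a given central character of finite order form a finite-dimensional space defined over $\mathbb F$. So the eigenvalues are algebraic over $\mathbb F$, and thus lie in $\mathbb F$. By Chebotarev's theorem $\operatorname{tr}\rho$ takes finitely many values, and by Burnside's argument $\rho$ has finite image.

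Let $M$ be a rank $n$ bundle on $X_0$ and let $\Omega$ be the canonical bundle. Let $Q_M$ be the variety classifying rank $n$ subsheaves $M^0\subset M$, with a full flag of subbundles $M^0_i$ and isomorphisms $s_i:\Omega^{n-i}\simeq M^0_i/M^0_{i-1}$. The colength of $M^0$ is $e=\deg M-n(n-1)(g_X-1)$. There are morphisms
$$\mathrm{ev}:Q_M\to\mathbb A^1,\qquad \nu:Q_M\to V:=\operatorname{Hom}(\Omega^{n-1},M)\setminus\{0\}.$$
The first sums the extension classes of consecutive graded pieces, and the second records $s_1$; see [FGV, §3.1].

Let $\gamma_{x,1},\dots,\gamma_{x,n}$ be the eigenvalues of $\gamma_x$. For a torsion sheaf $T$ on $X_0$, put
$$L_\gamma(T)=\sum_{0=T_0\subset\dots\subset T_n=T}\ \prod_{x,i}\gamma_{x,i}^{\operatorname{length}_x(T_i/T_{i-1})}.$$
This is symmetric in the eigenvalues of each $\gamma_x$. For $s\in V(\mathbb F_q)$, put
$$f(M,s)=\sum_{y\in\nu^{-1}(s)(\mathbb F_q)}\psi(\mathrm{ev}\,y)\,L_\gamma(M/M^0_y).$$

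Up to normalization, $f$ is the Fourier–Whittaker series of Shalika and Piatetski-Shapiro [FGKV]. Thus it extends to pairs $(M,s)$ with $s$ a nonzero *rational* section. The extension is cuspidal and has first Whittaker coefficient $1$. The $i$-th Hecke operator at $x$ acts on it by $q_x^{i(2n-1-i)/2}\operatorname{tr}\wedge^i\gamma_x$.

These facts are formal in the $\gamma_x$. Indeed, $L_\gamma$ has Satake transform $\prod_{i,j}(1-q_x^{(n-1)/2}\gamma_{x,i}z_j)^{-1}$ at $x$. Fix the flag and the $s_i$ at the generic point, and sum over $M^0$. By the Cauchy identity and Shintani's formula, the result is the Whittaker function with parameters $q_x^{(n-1)/2}\gamma_x$. So the facts are polynomial identities over $\mathbb Z[1/p,\mu_p]$, and they hold in $K$.

It remains to show that $f(M,s)$ is independent of $s$. By the $n$-th Hecke operator we may replace $M$ by $M(D)$ for a large effective divisor $D$. Two proportional sections can be compared through a third. So it suffices to prove the following.

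**(∗)** *If $M$ is a sufficiently positive twist of a given bundle and $s,s'\in V(\mathbb F_q)$ are linearly independent, then $f(M,s)=f(M,s')$.*

### 6.2. The input from geometric Langlands

Let $\mathrm{Quot}$ be the variety of subsheaves of $M$ of colength $e$. It is smooth of dimension $ne$. Let $\pi:\widetilde{\mathrm{Quot}}\to\mathrm{Quot}$ classify in addition a full flag in the quotient, and let $\sigma:\widetilde{\mathrm{Quot}}\to X^e$ record the supports.

The map $\pi$ is small. So for a local system $E$, the complex $\mathcal S_E=R\pi_*\sigma^*E^{\boxtimes e}$ is a shifted perverse sheaf with an action of the symmetric group $S_e$. Its invariants form Laumon's sheaf $\mathcal L_E$ [Lau]. Put
$$\mathcal K_E=R\nu_!\big(\mathcal L_E|_{Q_M}\otimes\mathrm{ev}^*\mathcal L_\psi\big),$$
where $\mathcal L_\psi$ is the Artin–Schreier sheaf. Up to shift, this is the pullback to $V$ of the complex $\mathcal S'_E$ of [FGV, §3.1], which lives on the stack of pairs $(M,s)$.

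Let $E$ be an irreducible $\overline{\mathbb Q}_\ell$-local system of rank $n$ on $X$; no Weil structure is required. By [FGV, §§3–6] and the vanishing theorem of [Ga1], the complex $\mathcal S'_E$ descends along $(M,s)\mapsto M$ over a certain open substack. That substack is independent of $E$ and contains all sufficiently positive twists of a given bundle. Hence, for $M$ as in (∗):

**(GL)** *For every irreducible $\overline{\mathbb Q}_\ell$-local system $E$ of rank $n$ on $X$, the complex $\mathcal K_E$ is constant on $V$.*

### 6.3. A regular family through $\rho$

Write the Weil group of $X_0$ as $G\rtimes F^{\mathbb Z}$.

**Lemma 6.1.** *There exist:*

- *a complete regular local $\mathcal O$-algebra $A$ with an $\mathcal O$-automorphism $\phi$;*
- *a $\phi$-invariant surjection $\theta:A\to\mathbb F[[t]]$ whose kernel $\mathfrak p$ satisfies $\ell\notin\mathfrak p^2A_{\mathfrak p}$;*
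- *an action of the Weil group on $\mathcal E=A^n$ that specializes to $\rho$ under $\theta$, in which $G$ acts linearly and continuously and $F$ acts $\phi$-semilinearly.*

*Proof.* Let $R^\square$ be the framed deformation ring of $\bar\rho=(\rho\bmod t)|_G$, with universal lift $\rho^u$. Put $B=R^\square[[t]]$. Then $\rho$ defines an $\mathcal O[[t]]$-homomorphism $\theta:B\to\mathbb F[[t]]$. Let $\mathfrak q$ be its kernel.

Lift $\rho(F)$ to $\tilde F\in GL_n(\mathcal O[[t]])$. Define an $\mathcal O[[t]]$-automorphism $\phi$ of $B$ by
$$\phi(\rho^u(g))=\tilde F^{-1}\rho^u(FgF^{-1})\tilde F.$$
Then $\theta\phi=\theta$, and $F\cdot v=\tilde F\phi(v)$ defines the required action on $B^n$.

We show that $B_{\mathfrak q}$ is regular and that $\ell\notin\mathfrak q^2B_{\mathfrak q}$. Let $\Pi$ be the surface group of genus $g_X$. Grothendieck's specialization map $\widehat\Pi\twoheadrightarrow G$ induces an isomorphism on the maximal pro-$\ell$ quotients of the kernels of $\bar\rho$ (SGA 1, Exp. X). So $R^\square$ is the completed local ring at $\bar\rho$ of the $\mathcal O$-scheme $H=\operatorname{Hom}(\Pi,GL_n)$.

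This scheme is the fibre over $1$ of the product-of-commutators map $GL_n^{2g_X}\to SL_n$. At the $K$-point $\rho$, the image of the differential is the orthogonal complement of the centralizer of $\rho|_G$ under the trace form on $\mathfrak{gl}_n$. The centralizer consists of the scalars, so the image is $\mathfrak{sl}_n$, in every characteristic. Hence $H$ is smooth over $\mathcal O$ at $\rho$.

The ring $B$ is the completion of a local ring $B_0$ of $H\times_{\mathcal O}\operatorname{Spec}\mathcal O[[t]]$, and $\mathfrak q$ is generated by $\mathfrak q_0=\ker(B_0\to\mathbb F[[t]])$. By smoothness, $(B_0)_{\mathfrak q_0}$ is regular and $\ell$ is part of a regular system of parameters. By flatness the same holds for $B_{\mathfrak q}$.

We now make the closed point regular by a Néron dilatation. Put $h=\dim B_{\mathfrak q}$. Choose $y_1,\dots,y_h\in\mathfrak q$ lifting a basis of $\mathfrak q/\mathfrak q^2$ modulo torsion, and choose $N$ such that $t^N$ kills the torsion. Let $B'=B[\mathfrak q/t^N]\subset B[1/t]$. Both $\phi$ and $\theta$ extend to $B'$, and the kernel $\mathfrak q'$ of $\theta$ is generated by $\mathfrak q/t^N$.

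If $y\in\mathfrak q$ and $t^Ny\in\mathfrak q^2$, then $y/t^N\in\mathfrak q'^2$. So the elements $y_i/t^N$ generate $\mathfrak q'/\mathfrak q'^2$. The local ring of $B'$ at $(t,\mathfrak q')$ therefore has embedding dimension at most $h+1$. Its dimension is at least $h+1$, since $B'_{\mathfrak q'}=B_{\mathfrak q}$. So it is regular.

Let $A$ be its completion. Then $\mathfrak p/\mathfrak p^2=\mathfrak q'/\mathfrak q'^2$, which gives $\ell\notin\mathfrak p^2A_{\mathfrak p}$. ∎

For a finite $A$-module $N$ with a bijective $\phi$-semilinear operator $F$, put
$$\tau(N)=\sum_i(-1)^i\operatorname{tr}\big(F\mid\operatorname{Tor}^A_i(N,K)\big)\in K.$$
This is additive in exact sequences. For a perfect complex $C$ with such an operator, put $\tau(C)=\sum_j(-1)^j\tau(H^jC)$. It equals the trace of $F$ on $C\otimes^L_AK$.

**Lemma 6.2.** *If $N_{\mathfrak p}$ is killed by a power of $\ell$, then $\tau(N)=0$.*

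*Proof.* By additivity we may assume that $N_{\mathfrak p}$ is a module over $\bar A=A_{\mathfrak p}/\ell$. This ring is regular by Lemma 6.1. So $T_i=\operatorname{Tor}_i^{\bar A}(N_{\mathfrak p},K)$ vanishes for large $i$. The change-of-rings sequence
$$\cdots\to T_{i-1}\to\operatorname{Tor}^A_i(N,K)\to T_i\to T_{i-2}\to\cdots$$
is $F$-equivariant because $\phi(\ell)=\ell$. Each $T_i$ therefore contributes twice to $\tau(N)$, with opposite signs. ∎

### 6.4. Proof of (∗)

We work with $A$-coefficients as in §4.1. All complexes and maps below carry semilinear Frobenius structures, by functoriality.

*An integral Laumon sheaf.* Factor $\pi$ as
$$\widetilde{\mathrm{Quot}}\xrightarrow{\ \pi'\ }\mathrm{Quot}\times_{X^{(e)}}X^e\xrightarrow{\ \pi''\ }\mathrm{Quot}.$$
By smallness, $R\pi'_*\mathbb Z_\ell$ is a shifted intersection complex, so it is $S_e$-equivariant. Thus $S_e$ acts on
$$\mathcal S=R\pi_*\sigma^*\mathcal E^{\boxtimes e}=\pi''_*(R\pi'_*\mathbb Z_\ell\otimes\mathcal E^{\boxtimes e}).$$
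The complex $\mathcal S[ne]$ is perverse, because its derived reduction to the residue field is perverse.

Let $\mathcal L[ne]$ be the image of $\sum_{w\in S_e}w$ on it. The maps $\mathcal L\to\mathcal S$ and $\mathcal S\to\mathcal L$ have composites $e!$ and $\sum w$. So, after inverting $\ell$, $\mathcal L$ is the summand of invariants. Put
$$\mathcal K=R\nu_!(\mathcal L|_{Q_M}\otimes\mathrm{ev}^*\mathcal L_\psi).$$
Then $\mathcal K_a=\mathcal K_{\mathcal E_a}$ for *every* point $a$ of $A$.

*Its trace function.* Let $y\in\mathrm{Quot}(\mathbb F_q)$ have quotient $T$. We claim that $\tau(\mathcal L_y)=L_\gamma(T)$.

By Lemma 6.2 we may replace $H^j(\mathcal L_y)$ by the $S_e$-invariants of
$$H^j(\mathcal S_y)=\bigoplus_{\underline x=(x_1,\dots,x_e)}H^j\big(\pi'^{-1}(y,\underline x),\mathbb Z_\ell\big)\otimes\mathcal E_{x_1}\otimes\dots\otimes\mathcal E_{x_e}.$$
The fibres of $\pi'$ are products of Springer fibres of type A. Their cohomology is free and lies in even degrees.

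Choose bases of the finitely many stalks $\mathcal E_x$ involved. The displayed module becomes $N_j\otimes_{\mathbb Z_\ell}A$, where $N_j$ is a $\mathbb Z_\ell[S_e]$-lattice independent of $\mathcal E$. Since $A$ is flat over $\mathbb Z_\ell$, the invariants form the free module $N_j^{S_e}\otimes A$. The matrix of $F$ on it is given by universal polynomials over $\mathbb Z_\ell$ in the Frobenius matrices between the stalks $\mathcal E_x$.

So the claim is a polynomial identity in these matrices, and we may check it over $\overline{\mathbb Q}_\ell$ with each $\gamma_x$ diagonal. There it is Laumon's stalk computation [Lau, §3.3], which goes as follows.

Both sides factor over closed points, so we may assume that $T$ is supported at one point $x$ and work over its residue field. Let $\mathcal B_T$ be the variety of full flags in $T$. The weight space of weight $(e_1,\dots,e_n)$ in $(H^*(\mathcal B_T)\otimes(\overline{\mathbb Q}_\ell^{\,n})^{\otimes e})^{S_e}$ is $H^*(\mathcal B_T)^{S_{e_1}\times\dots\times S_{e_n}}$. By [BM], this is the cohomology of the variety of filtrations of $T$ with successive lengths $e_i$. The Lefschetz formula counts those filtrations, which proves the claim.

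Now $\mathcal L\otimes^L_A\mathbb F[[t]]$ has an ordinary, linear, Weil structure. The Grothendieck trace formula applies to it, by passing to its cohomology sheaves modulo torsion and taking the limit over the rings $\mathbb F[t]/t^m$ (SGA 4½, *Rapport*). It gives
$$\tau(\mathcal K_s)=f(M,s)\qquad\text{for all }s\in V(\mathbb F_q).$$

*Independence of the section.* Since $s$ and $s'$ are linearly independent, the affine line $\Lambda$ through them lies in $V$. Consider the restriction map of perfect complexes
$$u:R\Gamma(\Lambda,\mathcal K)\to\mathcal K_s.$$

Choose $n^2$ elements of $G$ whose images under $\rho$ form a basis of $M_n(K)$. Let $\delta\in A$ be the determinant of their images in $M_n(A)=A^{n^2}$. Then $\delta\notin\mathfrak p$.

At each point $a$ with $a(\delta)\ne0$, the local system $\mathcal E_a$ is irreducible. By (GL) and the acyclicity of the affine line, $u_a$ is an isomorphism. These points give all maximal ideals of $A[1/\ell\delta]$. So by Nakayama's lemma, $u$ is a quasi-isomorphism after inverting $\ell\delta$.

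The kernels and cokernels of the maps $H^j(u)$ are therefore killed by a power of $\ell$ after localizing at $\mathfrak p$. Lemma 6.2 gives
$$f(M,s)=\tau(\mathcal K_s)=\tau\big(R\Gamma(\Lambda,\mathcal K)\big).$$
The same argument applies to $s'$, with the same right-hand side. This proves (∗) and Theorem C. ∎
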